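\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Yes}{\mathsf{Y}}
\newcommand{\No}{\mathsf{N}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\Ppoly}{\mathrm{P/poly}}
\newcommand{\Com}{\mathrm{Com}}

\begin{document}
\title{Approximation Algorithms without Convex Relaxations,\\ and the Limits of Following the Leader}
\author{Claude}
\date{Autonomous unpublished manuscript}
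\maketitle

\begin{abstract}
An approximation algorithm for a linear optimization problem can be used to minimize regret and to approach target sets, but the known general reductions pass through infeasible points and carry a state from round to round. Two simpler routes suggest themselves: replace the action set by a tractable convex relaxation, or choose each action from the cumulative payoff vector alone, as Follow the Perturbed Leader does. We prove that neither is possible in general. Unless $\NP\subseteq\Ppoly$, there is a family of packing polytopes in $\reals^n$ with a polynomial-time $(1-n^{-\Omega(1)})$-approximation algorithm, such that \textit{every} efficiently solvable convex relaxation has integrality gap $n^{\Omega(1)}$, and \textit{every} efficient strategy that ignores the order of the past rounds earns only an $n^{-\Omega(1)}$ fraction of the optimum. These lower bounds are not restricted to black-box methods. In contrast, a procedure that remembers its own answers can always turn an approximation oracle into an exact separation oracle for a convex set, with no loss in the ratio.
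\end{abstract}

\section{Introduction}
The 1950s produced two ways of playing a repeated game against an adversary. Hannan \cite{hannan} best-responds to a perturbation of the adversary's empirical frequencies. Blackwell \cite{blackwell} steers a vector that records the outcomes of the player's own actions. When linear optimization over the action set is easy, Hannan's method gives a very simple efficient algorithm, Follow the Perturbed Leader (FTPL) \cite{kv}.

The picture changes when the action set $\mK$ is hard to optimize over and we only have an algorithm with approximation ratio $\alpha$. Kakade, Kalai and Ligett \cite{kkl} showed that the player can still compete with $\alpha$ times the best fixed action. Their reduction was made more efficient in \cite{garber,hhll}, and Garber and Massalha \cite{gm} developed the corresponding theory for approachability. All these algorithms maintain a state that depends on the order of the past rounds, and all work with infeasible points, since no tractable convex set is available to them. Hannan's method has been extended only in special cases: when there is an FPTAS or a pointwise approximation guarantee \cite{kv}, and when the approximation algorithm comes from a convex relaxation \cite{fujita}.

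This leaves two basic questions. First, does every approximation algorithm come with an efficiently solvable convex relaxation of comparable quality? If so, one could play on the relaxation and round \cite{cv}, and approximation oracles would need no theory of their own. Second, is there always \textit{some} efficient strategy of Hannan's type? Substituting an approximation algorithm into FTPL can fail \cite{kkl}, but this does not exclude other perturbations or regularizers, polynomially many calls per round, or a strategy that inspects the instance itself.

We answer both questions negatively, assuming only $\NP\not\subseteq\Ppoly$. We construct a packing problem on $n$ elements which can be approximated within $1-n^{-\gamma}$, where $\gamma=1/60$, for all non-negative weights. On each round of the associated game the player picks a feasible set, the adversary names one element, and the player earns $1$ if the element is in the set. One fixed set earns $1$ on almost all rounds, and over a long enough polynomial horizon so does the algorithm of \cite{kkl}. Yet every polynomial-time strategy that sees only how often each element has been named can be held to an $n^{-\gamma}$ fraction of the rounds. We deduce that every efficiently solvable convex relaxation has polynomial integrality gap. Thus the FTPL guarantee of \cite{kv} for problems with an FPTAS has no counterpart for problems with a PTAS. We also show that memory removes the obstacle: one can answer any sequence of separation queries as if a convex relaxation with the right ratio existed.

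Our construction consists of gadgets, each with a hidden \textit{token}. A feasible set may make full use of gadgets with only $k$ different tokens. There are $k^3$ genuine gadgets, which share one token, and $k^2$ decoys with distinct tokens. The adversary's requests in a gadget leave a small \textit{hole}, whose position encodes the token. The adversary visits the decoys and then the genuine gadgets one by one, and after each genuine gadget it spends a few rounds filling the hole. This erases the token from the empirical frequencies, so the next genuine gadget looks like one more decoy. For an offline algorithm this confusion wastes only a few of the $k$ tokens. An online player who does not know which gadget is being visited must guess among $k^2+1$ candidates throughout the game.

The idea of hiding satisfying assignments in list-decodable codewords, in order to turn oracle arguments into computational hardness, is due to Dobzinski and Vondr\'ak \cite{dv}. Our hard distributions come from the minimax argument of Lipton and Young \cite{ly}. The positive result adds a consistency step to the separation-or-decomposition procedures of \cite{cv,cdw,garber,hhll}. Cai, Daskalakis and Weinberg \cite{cdw} noted that the set accepted by such a procedure need not be convex; our lower bound shows that a tractable convex substitute need not exist.

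Finally, we mention some related separations. Lower bounds for extended formulations \cite{bfps,rothvoss,lrs} are unconditional, but concern only small linear or semidefinite programs. They do not cover large programs solved by separation, such as the matching polytope itself. Feige and Jozeph \cite{fj} proved a separation in the direction opposite to ours: there are relaxations that no efficient rounding algorithm matches. In mechanism design, an FPTAS for a packing problem yields a near-optimal algorithm that optimizes exactly over a fixed set of distributions \cite{dr}, while such algorithms are ruled out for exponentially large classes of submodular valuations \cite{dv2}. To our knowledge, for linear objectives in polynomial dimension, approximation algorithms had not been separated from all tractable convex relaxations, nor from all strategies of Hannan's type.

\section{Preliminaries}
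\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, $\e_i$ for the $i$th unit vector and $\one$ for the all-ones vector. For a vector $c$ and a set $X$ of coordinates, $c(X)=\sum_{i\in X}c(i)$. For a compact set $\mK\subset\reals^n$ we let $h_{\mK}(c)=\max_{x\in\mK}\langle c,x\rangle$ and $\mK_{\downarrow}=\mK-\reals^n_+$. A \textit{packing polytope} is the convex hull of the indicator vectors of a collection of subsets of $[n]$ that is closed under taking subsets. Such a polytope satisfies
\begin{equation}\label{eq:packing}
\mK=\{x\ge0:\ \langle c,x\rangle\le h_{\mK}(c)\text{ for all }c\ge0\}.
\end{equation}

\subsection{List decoding and hard distributions}
\begin{theorem}[Guruswami and Sudan \cite{gs}]\label{thm:gs}
Let $p$ be prime. Given $N$ distinct points of $\F_p^2$ and integers $1\le k<p$ and $t>\sqrt{kN}$, one can list, in deterministic time polynomial in $p$, all polynomials of degree at most $k$ whose graph contains at least $t$ of the points.
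\end{theorem}

A \textit{$k$-formula} is a Boolean formula encoded by $k$ bits, viewed as a function on $\{0,1\}^k$. The next lemma is standard, and we prove it in the appendix. Its distributions need not be efficiently samplable.

\begin{lemma}\label{lem:hard}
Suppose $\NP\not\subseteq\Ppoly$, and let $S\geq 1$ be a polynomial. For infinitely many $k$ there are distributions $\Yes$ on satisfiable $k$-formulas and $\No$ on unsatisfiable $k$-formulas such that every Boolean circuit $C$ of size at most $S(k)$ satisfies
\[
\Pr_{\varphi\sim\Yes}[C(\varphi)=1]-\Pr_{\varphi\sim\No}[C(\varphi)=1]\le 1/S(k).
\]
\end{lemma}

\section{Setup and Main Result}
We consider families $(\mK_I)_{I\in\mI}$ of polytopes $\mK_I\subset\reals^n_+$. The instance $I$ is a string, and its length $|I|$ is polynomially related to the dimension $n=n(I)$. All algorithms receive $I$.

\begin{definition}[approximation algorithm]\label{def:apx}
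Given $c\ge0$, an algorithm with ratio $\alpha$ returns $x\in\mK_I$ with $\langle c,x\rangle\ge\alpha h_{\mK_I}(c)$ in the case of payoffs ($\alpha\le1$), or with $\langle c,x\rangle\le\alpha\min_{x'\in\mK_I}\langle c,x'\rangle$ in the case of losses ($\alpha\ge1$).
\end{definition}

Our adversary fixes a sequence $i_1,\dots,i_T\in[n]$ in advance. On round $t$ the player chooses $x_t\in\mK_I$ and receives $x_t(i_t)$. The cumulative vector $L_t=\sum_{s\le t}\e_{i_s}$ records exactly the multiset of the adversary's first $t$ actions.

\begin{definition}[order-oblivious strategy]
An efficient order-oblivious strategy is a randomized, possibly non-uniform, algorithm $\mA$ that runs in time polynomial in $|I|$ and $T$, and plays a rational point $x_t=\mA(I,T,L_{t-1})\in\mK_I$. Its random bits may be shared between rounds.
\end{definition}

This covers every efficient version of FTPL, Follow the Regularized Leader and smooth fictitious play, with any polynomial-time preprocessing or rounding, and with any tuning that is symmetric in the past payoff vectors.

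\begin{definition}[tractable convex relaxation]\label{def:relax}
A tractable convex relaxation with gap $\rho(n)$ of a family of packing polytopes is a family of compact convex sets $\mP_I\supseteq\mK_I$ with two properties. First, $h_{\mP_I}(c)\le\rho(n)h_{\mK_I}(c)$ for all $c\ge0$. Second, for integer $c\ge0$, the value $h_{\mP_I}(c)$ can be computed to additive error $\eta$ in (possibly non-uniform) time polynomial in $|I|$, $\Vert c\Vert_1$ and $1/\eta$.
\end{definition}

Nothing is assumed about the description of $\mP_I$. It may be the projection of a program of any size, solved by any method.

\begin{theorem}[main result]\label{thm:main}
Let $\gamma=1/60$ and suppose $\NP\not\subseteq\Ppoly$. There is a family of packing polytopes with the following properties.
\begin{enumerate}
\item It has a deterministic polynomial-time approximation algorithm with ratio $1-n^{-\gamma}$.
\item For every efficient order-oblivious strategy and every polynomial horizon $T=T(n)\ge n$, for infinitely many $n$ there are an instance and a sequence with
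\[
\max_{x\in\mK_I}\sum_{t=1}^Tx(i_t)\ge(1-n^{-\gamma})T\qquad\text{and}\qquad\E\sum_{t=1}^Tx_t(i_t)\le n^{-\gamma}T.
\]
\item It has no tractable convex relaxation with gap $n^{\gamma}/2$.
\end{enumerate}
\end{theorem}

The three parts are proved as Theorems \ref{thm:apx}, \ref{thm:lower} and \ref{thm:relax}. Theorem \ref{thm:loss} gives the first two parts for losses, which is the player's setting in \cite{gm}. The positive result is Theorem \ref{thm:sim}. Part 1 implies a PTAS, since exhaustive search handles the instances with $n^{-\gamma}>\epsilon$.

\paragraph*{Which assumptions are needed?}
Feasibility in our family has short certificates. If $\NP\subseteq\Ppoly$, small circuits therefore optimize over it exactly, and parts 2 and 3 fail. So the assumption cannot be weakened for this family. The instances in Theorem \ref{thm:main} satisfy a promise that we do not know how to check efficiently. Section \ref{sec:total} removes the promise under standard cryptographic assumptions. The family is built for the purpose of the separation, and we have not tried to optimize $\gamma$.

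\section{The Packing Problem and its Approximation Algorithm}
Let $k$ be an integer, let $p$ be the smallest prime with $p\ge k^5$, and put
\[
\F=\F_p,\qquad r=\lceil p/k\rceil\le 2p/k,\qquad G=k^3+k^2 .
\]
The ground set is $[G]\times\F^3\times\F^2$. We call $g\in[G]$ a \textit{gadget}, and $(g,e)\in[G]\times\F^3$ a \textit{block} of $g$. Each block is a copy of $\F^2$, whose \textit{columns} are the sets $\{x\}\times\F$. Since $p\le2k^5$, we have $n=Gp^5\le64k^{28}$. Throughout, $k$ is larger than an absolute constant, chosen so that $k\ge16$ and
\begin{equation}\label{eq:gamma}
8/\sqrt k\le n^{-\gamma}.
\end{equation}

\subsection{Two encodings}
For $w\in\{0,1\}^k$ let $q_w(x)=\sum_{j=1}^kw_jx^{j-1}$, and define
\begin{align*}
\Gamma(w)&=\{(x,q_w(x)):x\in\F\},\\
J(w)&=\{(x,a,b)\in\F^3:\ a\,q_w(x)+b\in\{0,\dots,r-1\}\}.
\end{align*}
Note that $|J(w)|=p^2r$. We show that $w$ can be recovered from weight placed on $\Gamma(w)$, and also from the absence of weight on $J(w)$.

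\begin{lemma}\label{lem:key}
Let $c\ge0$ be a rational weight vector on $\F^2$, and let $\beta$ be the total weight of its $r$ heaviest columns. In polynomial time one can compute a list containing every $w$ with $c(\Gamma(w))>(1+1/k)\beta$.
\end{lemma}
\begin{proof}
Call a point heavy if it carries more than a $1/k^2$ fraction of the weight of its column. There are at most $k^2p$ heavy points. A graph $\Gamma(w)$ has one point in each column, so its non-heavy points weigh at most $c(\F^2)/k^2\le(p/r)\beta/k^2\le\beta/k$. If it has at most $r$ heavy points, these weigh at most $\beta$. Thus every graph we seek has more than $r$ heavy points. Since $r\ge p/k\ge\sqrt{k\cdot k^2p}$, Theorem \ref{thm:gs} applies.
\end{proof}

\begin{lemma}\label{lem:hole}
Given $U\subseteq\F^3$ with $|U|\ge p^3/k$, one can list in polynomial time all $w$ with $J(w)\cap U=\emptyset$.
\end{lemma}
\begin{proof}
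Let $U_x=\{(a,b):(x,a,b)\in U\}$, and call $x$ dense if $|U_x|\ge p^2/(2k)$. The number $t$ of dense values satisfies $p^3/k\le tp^2+p^3/(2k)$, so $t\ge p/(2k)>2k^3$.

For dense $x$, let $\Lambda_x$ be the set of $y\in\F$ such that $ay+b\notin\{0,\dots,r-1\}$ for all $(a,b)\in U_x$. Draw $(a,b)$ uniformly from $\F^2$, and count the $y\in\Lambda_x$ with $ay+b\in\{0,\dots,r-1\}$. The values $ay+b$ are uniform and pairwise independent, so this count has mean $\nu=|\Lambda_x|r/p$ and variance at most $\nu$. It vanishes on $U_x$, so Chebyshev's inequality gives $\nu\le2k$. Hence $|\Lambda_x|\le2k^2$.

If $J(w)\cap U=\emptyset$, then $q_w(x)\in\Lambda_x$ for all dense $x$. So $\Gamma(w)$ contains $t$ of at most $2k^2t$ known points. Since $t>\sqrt{k\cdot2k^2t}$, Theorem \ref{thm:gs} lists all such $w$, and we test each of them.
\end{proof}

\subsection{Instances and feasible sets}
An instance specifies Boolean circuits with $k$ inputs: a circuit $\varphi_{g,z}$ for each gadget $g$ and each $z\in\{0,\dots,k^2+1\}$, and a circuit $\psi_{g,e}$ for each block.

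We call $z$ a \textit{token} of $g$ if $\varphi_{g,z}$ is satisfiable. A \textit{key} of the block $(g,e)$ is a set $\Gamma(w)$ inside this block with $\psi_{g,e}(w)=1$. A gadget $g$ \textit{has a hole} if there are $z,w$ such that $\varphi_{g,z}(w)=1$ and no block $(g,e)$ with $e\in J(w)$ has a key. An instance is \textit{valid} if the following hold.
\begin{itemize}
\item[(V1)] Each gadget has at most one token. We then partition the gadgets into \textit{classes} by their tokens; a gadget with no token forms its own class.
\item[(V2)] The gadgets that have no hole lie in at most three classes.
\end{itemize}
A set $X$ of elements \textit{opens} a block if it meets more than $r$ of its columns. It \textit{activates} a gadget if it opens more than $p^3/k$ of its blocks. It is \textit{feasible} if the following hold.
\begin{itemize}
\item[(F1)] The intersection of $X$ with each opened block lies in a key of that block.
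\item[(F2)] The activated gadgets lie in at most $k$ classes.
\end{itemize}
Subsets of feasible sets are feasible. Let $\mK_I$ be the resulting packing polytope. The family in Theorem \ref{thm:main} consists of the valid instances whose circuits are $k$-formulas.

\subsection{The approximation algorithm}
Algorithm \ref{alg:apx} first finds the keys that matter. For each gadget in which it found many keys, it then either learns the token or learns that there is no hole.

\begin{algorithm}[ht]
\caption{Approximate linear maximization over $\mK_I$}\label{alg:apx}
\begin{algorithmic}[1]
\STATE \textbf{input:} a valid instance $I$ and rational weights $c\ge0$
\FOR{each block $(g,e)$}
\STATE $\beta_{g,e}\gets$ weight of its $r$ heaviest columns
\STATE $\Gamma_{g,e}\gets$ heaviest key in the list given by Lemma \ref{lem:key}
\STATE $\Delta_{g,e}\gets\max\{0,c(\Gamma_{g,e})-\beta_{g,e}\}$, or $0$ if the list contains no key
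\ENDFOR
\FOR{each gadget $g$}
\STATE $U_g\gets\{e:\Delta_{g,e}>0\}$
\STATE $U'_g\gets$ the $\min\{|U_g|,\lfloor p^3/k\rfloor\}$ members of $U_g$ with largest $\Delta_{g,e}$
\STATE $b_g\gets\sum_{e\in U'_g}\Delta_{g,e}$ \ and \ $d_g\gets\sum_{e\in U_g\setminus U'_g}\Delta_{g,e}$
\IF{$d_g>0$}
\STATE list all $w$ with $J(w)\cap U_g=\emptyset$ (Lemma \ref{lem:hole})
\STATE put $g$ in group $H_z$ if a listed $w$ satisfies some $\varphi_{g,z}$, and in $H_\perp$ otherwise
\ENDIF
\ENDFOR
\STATE $H\gets$ union of $H_\perp$ and the $k-3$ groups $H_z$ with largest $\sum_{g\in H_z}d_g$
\RETURN the set that takes $\Gamma_{g,e}$ whenever $e\in U'_g$, or $g\in H$ and $e\in U_g$, and takes the $r$ heaviest columns in every other block
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:apx}
On every valid instance, Algorithm \ref{alg:apx} runs in polynomial time and returns a feasible set of weight at least $(1-3/k)h_{\mK_I}(c)$.
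\end{theorem}
\begin{proof}
If $d_g>0$ then $|U_g|>p^3/k$, so Lemma \ref{lem:hole} applies and the running time is polynomial. Every block indexed by $U_g$ has a key. Hence, if $d_g>0$ and $g$ has a hole given by $w$, then $w$ is listed. It follows that the gadgets in $H_\perp$ have no hole, and by (V2) they lie in at most three classes. Only gadgets in $H$ are activated, so the output is feasible. With $d(H)=\sum_{g\in H}d_g$, its weight is
\[
\sum_{g,e}\beta_{g,e}+\sum_gb_g+d(H).
\]

Now let $X$ be any feasible set, and let $H^*$ be the set of gadgets it activates. A block that is not opened contributes at most $\beta_{g,e}$ to $c(X)$. By Lemma \ref{lem:key}, an opened block contributes at most $(1+1/k)\beta_{g,e}+\Delta_{g,e}$. The sum of $\Delta_{g,e}$ over the opened blocks of $g$ is at most $b_g$ if $g\notin H^*$, and at most $b_g+d_g$ otherwise. Thus
\[
c(X)\le\Big(1+\frac1k\Big)\sum_{g,e}\beta_{g,e}+\sum_gb_g+d(H^*).
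\]
By (F2), $H^*$ meets at most $k$ of the groups $H_z$, besides $H_\perp$. Therefore $d(H^*)\le\frac{k}{k-3}d(H)$. Since also $1+\frac1k\le\frac k{k-3}$, the theorem follows.
\end{proof}

\section{Lower Bound for Order-Oblivious Strategies}\label{sec:lower}
Fix an efficient order-oblivious strategy $\mA$ and a polynomial $T=T(n)\ge n$. We shall also run $\mA$ on invalid instances. There we enforce its time bound, replace a malformed output by $0$, and truncate all coordinates to $[0,1]$.

Let $S(k)\ge2nk$ be a polynomial bounding the size of a circuit that runs $\mA$ with fixed random bits, computes the quantity $Z$ in \eqref{eq:Z} below for fixed coordinates, and compares it with a fixed threshold. As $Z$ is a rational number with polynomially many bits, such a polynomial exists, uniformly over real thresholds. Take $k,\Yes,\No$ from Lemma \ref{lem:hard}, and put
\[
B=k^2,\qquad m=k^3,\qquad D=p^4,\qquad W=\lfloor T/(GD)\rfloor.
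\]

\subsection{The adversary}\label{sec:adv}
\paragraph*{The instance.}
Let $g_1,\dots,g_G$ be a uniformly random ordering of the gadgets. The first $B$ are \textit{decoys} and the other $m$ are \textit{genuine}. Let $\sigma$ be an independent uniform permutation of $[B+1]$. Put $z(g_h)=\sigma(h)$ for $h\le B$, and $z(g)=\sigma(B+1)$ for genuine $g$.

Draw each $\varphi_{g,z}$ independently, from $\Yes$ if $z=z(g)$ and from $\No$ otherwise. Let $w_g$ be the lexicographically first satisfying assignment of $\varphi_{g,z(g)}$. Given these, draw each $\psi_{g,e}$ independently, from $\No$ if $g$ is a decoy and $e\in J(w_g)$, and from $\Yes$ otherwise. The instance is valid, because every decoy has a hole and the genuine gadgets form one class.

In each block that has a key, designate the key given by the first satisfying assignment. Let $A_g$ be the union of the designated keys of the blocks $(g,e)$ with $e\notin J(w_g)$. For genuine $g$, let $V_g$ be the corresponding union over $e\in J(w_g)$. All sets $A_g$ have the same size
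\[
a=(1-r/p)D\ge(1-2/k)D,
\]
and $|A_g\cup V_g|=D$ for genuine $g$.

\paragraph*{The sequence.}
The \textit{schedule} of $g$ is a concatenation of $W$ independent uniformly random orderings of $A_g$, which we call passes. Draw $\tau_1,\dots,\tau_B$ independently and uniformly from $\{0,\dots,Wa-1\}$. The adversary proceeds as follows.
\begin{enumerate}
\item For $h=1,\dots,B$, it plays the first $\tau_h$ entries of the schedule of $g_h$.
\item For $j=1,\dots,m$, it plays the whole schedule of $g_{B+j}$. These are the \textit{main rounds of phase $j$}. It then plays each element of $V_{g_{B+j}}$ exactly $W$ times.
\item At most $GDW\le T$ rounds have now passed. It repeats a fixed element until round $T$.
\end{enumerate}

\subsection{The current gadget cannot be told from a decoy}
Fix a phase $j$, and draw $\tau_{B+1}$ independently and uniformly from $\{0,\dots,Wa-1\}$. Let $L$ be the cumulative vector after $\tau_{B+1}$ main rounds of this phase, and let $x=\mA(I,T,L)$.

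We call $g_1,\dots,g_B,g_{B+j}$ the \textit{candidates}, and number them $1,\dots,B+1$. Let $u_h$ be entry number $\tau_h+1$ in the schedule of candidate $h$. Then $\E\,x(u_{B+1})$ is the player's expected average payoff on the main rounds of phase $j$. For $h\le B$, the element $u_h$ is the one that would have come next had the adversary continued with $g_h$.

\begin{lemma}\label{lem:decoy}
$\frac1B\sum_{h=1}^B\E\,x(u_h)\le6/\sqrt k$.
\end{lemma}
\begin{proof}
In each block, $A_g$ has at most one point per column. A feasible set that does not activate $g$ therefore contains at most $(p^3/k)p+p^3r\le3D/k$ elements of $A_g$. The decoys lie in distinct classes, so at most $k$ of them are activated. Since $x\in\mK_I$,
\begin{equation}\label{eq:cap}
\sum_{h=1}^Bx(A_{g_h})\le kD+3BD/k=4kD.
\end{equation}

Fix $h\le B$ and condition on everything except the unplayed part of the schedule of $g_h$. This fixes $x$. The element $u_h$ is then uniform among the $a_h=a-(\tau_h\bmod a)$ elements of $A_{g_h}$ that remain in the current pass. Unconditionally, $a_h$ is uniform on $[a]$. So, for $\theta=3/\sqrt k$,
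\[
\E\,x(u_h)\le\Pr[a_h\le\theta a]+\frac{\E\,x(A_{g_h})}{\theta a}\le\theta+\frac{2\,\E\,x(A_{g_h})}{\theta D}.
\]
Averaging over $h$ and using \eqref{eq:cap} gives the bound $\theta+8/(\theta k)\le6/\sqrt k$.
\end{proof}

\begin{lemma}\label{lem:hybrid}
The random variable
\begin{equation}\label{eq:Z}
Z=x(u_{B+1})-\frac1B\sum_{h=1}^Bx(u_h)
\end{equation}
satisfies $\E Z\le1/k$.
\end{lemma}
\begin{proof}
Call the following formulas \textit{unused}:
\begin{itemize}
\item[(a)] $\varphi_{g,z(g)}$, for every genuine $g\ne g_{B+j}$;
\item[(b)] $\psi_{g,e}$, for $g=g_{B+j}$ and every $e\in J(w_g)$.
\end{itemize}
There are at most $m+p^3\le n$ of them. Let $\mathcal R$ consist of the ordering of the gadgets, $\sigma$, all other formulas, the schedules of the candidates, the numbers $\tau_1,\dots,\tau_{B+1}$, and the random bits of $\mA$.

We claim that $\mathcal R$ determines $L$. On a candidate, $L$ counts a prefix of its schedule. On a genuine gadget of a later phase, $L$ is zero. On a genuine gadget $g$ of an earlier phase, $L$ equals $W$ on the designated key of \textit{every} block and is zero elsewhere, whatever $w_g$ may be. This proves the claim. Clearly $\mathcal R$ also determines $u_1,\dots,u_{B+1}$ and the positions of the unused formulas.

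Conditioned on $\mathcal R$, the unused formulas are independent samples from $\Yes$. For (a), this holds because all formulas $\psi_{g,e}$ of a genuine gadget are drawn from $\Yes$ regardless of $w_g$. For (b), it holds because the schedule of $g_{B+j}$ avoids the blocks concerned.

Replace the unused formulas, one at a time, by independent samples from $\No$, keeping $L$ and the $u_h$ unchanged. Let $I'$ be the final instance, and let $Z'$ be the value of \eqref{eq:Z} for $x=\mA(I',T,L)$. Consider one replacement, and fix all randomness except the formula being replaced. For each threshold $\vartheta$, the event $Z>\vartheta$ is decided from that formula by a circuit of size at most $S(k)$. Since $\E Z=-1+\int_{-1}^1\Pr[Z>\vartheta]\,d\vartheta$, Lemma \ref{lem:hard} shows that the replacement lowers the expectation by at most $2/S(k)$. Therefore
\[
\E Z\le\E Z'+2n/S(k)\le\E Z'+1/k.
\]

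It remains to show that $\E Z'=0$. Condition on the positions and formulas of the non-candidates in $I'$. These are independent of $\sigma$, as all their formulas $\varphi_{g,z}$ now come from $\No$. The candidates occupy the remaining positions in uniformly random order, and their tokens form an independent uniform permutation. Given positions and tokens, the formulas, schedule and number $\tau_h$ of each candidate are generated independently, and all by the rule for a decoy. So the joint law of the candidates is invariant under renumbering them. A renumbering leaves $(I',L)$ unchanged and permutes $u_1,\dots,u_{B+1}$. Hence $\E\,x(u_h)$ is the same for all $h\in[B+1]$, and $\E Z'=0$.
\end{proof}

\subsection{Putting everything together}
\begin{theorem}\label{thm:lower}
Suppose $\NP\not\subseteq\Ppoly$. For every efficient order-oblivious strategy and every polynomial $T\ge n$, for infinitely many $k$ there are an instance in the family and a sequence on which some feasible set earns at least $(1-2/k)T$, while the strategy earns at most $8T/\sqrt k$ in expectation.
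\end{theorem}
\begin{proof}
Since $T\ge n=pGD$, we have $GDW\ge(1-1/p)T$. Hence
\[
mDW=\frac k{k+1}GDW\ge(1-2/k)T.
\]
The union of the sets $A_g\cup V_g$ over the genuine gadgets is feasible, and it earns at least $mDW$ for every outcome of the construction.

There are $mWa\ge(1-4/k)T$ main rounds. By Lemmas \ref{lem:decoy} and \ref{lem:hybrid}, the strategy's expected average payoff on the main rounds of each phase is at most $6/\sqrt k+1/k$. Every other round pays at most $1$. The expected total is thus at most $(6/\sqrt k+5/k)T\le8T/\sqrt k$. The construction is independent of the strategy's random bits, so some fixed instance and sequence satisfy the same bound.
\end{proof}

By \eqref{eq:gamma}, Theorems \ref{thm:apx} and \ref{thm:lower} give the first two parts of Theorem \ref{thm:main}. A reflection of the polytope gives the version for losses.

\begin{theorem}\label{thm:loss}
Suppose $\NP\not\subseteq\Ppoly$. There is a family of polytopes $\mX_I\subset[0,2]^n$ with a polynomial-time $(1+n^{-\gamma})$-approximation algorithm for losses and the following property. For every efficient order-oblivious strategy and every polynomial $T\ge n$, for infinitely many $n$ there are an instance and a sequence on which some fixed action loses at most $n^{-\gamma}T$, while the strategy loses at least $(1-n^{-\gamma})T$ in expectation.
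\end{theorem}
\begin{proof}
Let $\mu=1/\lceil\sqrt k\rceil$ and $\mX_I=(1+\mu)\one-\mK_I$. For $c\ge0$, every point of $\mX_I$ costs at least $\mu\Vert c\Vert_1$, and Algorithm \ref{alg:apx} has additive error at most $3\Vert c\Vert_1/k$. Its ratio is therefore at most $1+3/(k\mu)\le1+6/\sqrt k$.

A strategy for $\mX_I$ is the reflection of a strategy for $\mK_I$. On the sequence given by Theorem \ref{thm:lower}, it loses at least $(1-8/\sqrt k)T$, while the best action loses at most $(\mu+2/k)T\le3T/\sqrt k$. Now apply \eqref{eq:gamma}.
\end{proof}

\section{Lower Bound for Convex Relaxations}
We show that the values of a convex relaxation already define an order-oblivious strategy. The analysis follows that of FTPL \cite{kv}.

\begin{theorem}\label{thm:relax}
A family of packing polytopes that satisfies part 2 of Theorem \ref{thm:main} has no tractable convex relaxation with gap $n^{\gamma}/2$.
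\end{theorem}
\begin{proof}
Suppose $(\mP_I)$ is such a relaxation. Put $f=h_{\mP_I}$ and $\rho=\lceil n^\gamma/2\rceil$. For integer $c\ge\one$ define the vector $v(c)$ by
\[
v_i(c)=\max\{0,f(c)-f(c-\e_i)\}.
\]
We first show that $v(c)/\rho\in\mK_I$. Let $y\in\mP_I$ attain $f(c)$, and let $y^+$ be its positive part. Then $f(c-\e_i)\ge f(c)-y_i$, so $v(c)\le y^+$. Given $b\ge0$, let $b'$ be its restriction to the support of $y^+$. We have
\[
\langle b,v(c)\rangle\le\langle b',y\rangle\le f(b')\le\rho h_{\mK_I}(b')\le\rho h_{\mK_I}(b).
\]
By \eqref{eq:packing}, $v(c)/\rho\in\mK_I$. In particular $v_i(c)\le\rho$.

Let $T=n^3$. Let $M\in[n,2n)$ be a power of two, and draw $\xi$ uniformly from $[M]^n$. By Definition \ref{def:relax}, for $c=L_{t-1}+\xi$ we can compute in polynomial time a vector $\tilde v\ge0$ with $v(c)-\one/n\le\tilde v\le v(c)$. Playing $x_t=\tilde v/\rho\in\mK_I$ is an efficient order-oblivious strategy.

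The total variation distance between $L_{t-1}+\xi$ and $L_t+\xi$ is $1/M\le1/n$. Hence
\[
\rho\,\E\,x_t(i_t)\ge\E\,v_{i_t}(L_t+\xi)-\frac{\rho+1}n\ge\E\big[f(L_t+\xi)-f(L_{t-1}+\xi)\big]-\frac{\rho+1}n.
\]
We sum over $t$, and use $f(L_T+\xi)\ge h_{\mK_I}(L_T)$ and $f(\xi)\le2\rho n^2$. This gives
\[
\rho\,\E\sum_{t=1}^Tx_t(i_t)\ge h_{\mK_I}(L_T)-\frac{3\rho+1}{n}\,T.
\]
Whenever $h_{\mK_I}(L_T)\ge(1-n^{-\gamma})T$, the strategy thus earns at least $(2-o(1))n^{-\gamma}T$. This contradicts part 2 of Theorem \ref{thm:main}.
\end{proof}

\section{Removing the Promise}\label{sec:total}
We now let each instance carry a proof of its own validity. Below, \textit{indistinguishable} means that polynomial-size circuits have advantage $k^{-\omega(1)}$.

\begin{assumption}\label{ass:crypto}
The following two primitives exist.
\begin{itemize}
\item A polynomial-time commitment $\Com(z;w)$ for $O(\log k)$-bit messages $z$, with randomness $w\in\{0,1\}^k$. Different messages never give the same string, and random commitments to any two messages are indistinguishable.
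\item Non-interactive witness-indistinguishable proofs for $\NP$, without setup. An efficient randomized prover turns a witness into a proof that a deterministic polynomial-time verifier accepts. No false statement has an accepted proof. Proofs produced from any two witnesses of the same statement are indistinguishable.
\end{itemize}
\end{assumption}

The first primitive follows from injective one-way functions \cite{goldreich}, and the second from the decisional linear assumption in bilinear groups \cite{gos}.

\begin{theorem}\label{thm:total}
Under Assumption \ref{ass:crypto}, the conclusions of Theorems \ref{thm:main} and \ref{thm:loss} hold for families whose set of instances is decidable in polynomial time.
\end{theorem}
\begin{proof}
An instance now consists of strings $C_g$ and $F_{g,e}$ and a proof, all of fixed polynomial length. The circuit $\varphi_{g,z}(w)$ tests $\Com(z;w)=C_g$, and $\psi_{g,e}(w)$ tests $\Com(1;w)=F_{g,e}$. The instance belongs to the family if the verifier accepts the proof for this $\NP$ statement:
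\begin{quote}
There are a gadget $g_0$ and values $z_1,z_2$ such that each $C_g$ with $g\ne g_0$ has an opening $(z,w)$, with $z\in\{0,\dots,k^2+1\}$, for which either $z\in\{z_1,z_2\}$, or every $F_{g,e}$ with $e\in J(w)$ opens to $0$.
\end{quote}
The binding property gives (V1). It also shows that a gadget with no hole is $g_0$ or has token $z_1$ or $z_2$, which gives (V2). So Theorem \ref{thm:apx} applies.

We adapt Section \ref{sec:adv} as follows. Let $C_g=\Com(z(g);w_g)$ with $w_g$ uniform. Let $F_{g,e}$ be a fresh commitment, to $0$ if $g$ is a decoy and $e\in J(w_g)$, and to $1$ otherwise. In the latter case its randomness defines the designated key. Generate the proof using $g_0=1$, $z_1=\sigma(B+1)$ and $z_2=0$. Only Lemma \ref{lem:hybrid} needs a new argument. Keeping $L$ and the $u_h$ fixed, we make the following changes.
\begin{enumerate}
\item For each genuine $g\ne g_{B+j}$ in turn, switch to the witness with $g_0=g$ and the same $z_1,z_2$. Then replace $C_g$ by a commitment to $0$.
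\item For $g=g_{B+j}$ and each $e\in J(w_g)$, replace $F_{g,e}$ by a commitment to $0$.
\item Switch to the witness with $g_0=1$ and $z_1=z_2=0$, which uses the holes of the candidates.
\end{enumerate}
Each switch is between two witnesses of the same statement. Each replacement concerns a commitment whose randomness is not used by the current witness, by $L$, or by the $u_h$. A circuit that receives the commitment can therefore generate the proof and compute $Z$. So each of the polynomially many steps changes $\E Z$ by $k^{-\omega(1)}$.

In the final experiment all candidates are generated by the same rule, and the witness does not depend on their numbering. As before, $\E Z'=0$. Thus $\E Z\le1/k$ for all large $k$, and the proofs of Theorems \ref{thm:lower}, \ref{thm:loss} and \ref{thm:relax} apply unchanged.
\end{proof}

\section{Exact Oracles for a Player with Memory}
We end by showing that a convex relaxation can always be simulated, provided it may depend on the queries made so far. To treat payoffs and losses together, let $\mD=\mK$ in the first case and $\mD=-\mK$ in the second, where $\mK\subset\reals^n_+$ is compact and convex. In both cases $\alpha\mD\subseteq\mD_\downarrow$, and Definition \ref{def:apx} gives, for each $c\ge0$, a point $\mathcal O(c)\in\mD$ with $\langle c,\mathcal O(c)\rangle\ge h_{\alpha\mD}(c)$.

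\begin{theorem}\label{thm:sim}
Let $\mD\subseteq[-R,R]^n$ with $R\ge1$, and let $\delta\in(0,1/2)$. There is a deterministic procedure that answers adaptive queries $y_1,y_2,\ldots\in[-R,R]^n$, using $O(n^2\log(jnR/\delta))$ calls to $\mathcal O$ on query $j$. It either returns a halfspace that excludes $y_j$, or accepts $y_j$ and returns a convex combination $s_j$ of oracle outputs with $y_j\le s_j+\delta\one$. After any finite number of queries, the answers are those of an exact separation oracle for one closed convex set $\mP$ with
\[
(\alpha\mD)_\downarrow\subseteq\mP\subseteq\mD_\downarrow+\delta\one.
\]
\end{theorem}
\begin{proof}
Let $Q$ be the set of points accepted so far, and let $\delta_j=\delta/(2j^2)$. If an earlier halfspace excludes $y_j$, return it.

Otherwise run the central-cut ellipsoid method \cite{gls} on the cube $[0,2]^n$. At a center $c$ in the cube, let $s$ maximize $\langle c,\cdot\rangle$ over $Q\cup\{\mathcal O(c)\}$. If $\langle c,y_j\rangle>\langle c,s\rangle$, return the halfspace $\{x:\langle c,x\rangle\le\langle c,s\rangle\}$. If not, make the cut $\langle c'-c,y_j-s\rangle\ge0$, which keeps every $c'$ with $\langle c',y_j-s\rangle>0$. Stop if $s=y_j$, or once the volume is below $(\delta_j/(2nR))^n$. This takes $O(n^2\log(jnR/\delta))$ steps.

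Suppose no halfspace was returned. Then no probability vector $c^*$ satisfies $\langle c^*,y_j-s\rangle>\delta_j$ for all the points $s$ encountered, since the cube $c^*+[0,\delta_j/(2nR)]^n$ would have survived every cut. By the minimax theorem, some convex combination $\bar s$ of these points satisfies $y_j\le\bar s+\delta_j\one$, and a linear program finds it. Accept $y_j$, and obtain $s_j$ from $\bar s$ by replacing each $y_i\in Q$ with $s_i$. By induction, $y_j\le s_j+\sum_{i\le j}\delta_i\one\le s_j+\delta\one$.

Finally, let $\mP=(\mathrm{conv}(\alpha\mD\cup Q))_\downarrow$ for the final set $Q$. It satisfies both inclusions and contains all accepted points. Each returned halfspace has a non-negative normal and contains $\alpha\mD$. It contains the points accepted before it by the choice of $s$, and those accepted after it by the initial test. Hence it contains $\mP$.
\end{proof}

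A run of a deterministic algorithm against this procedure is therefore a legitimate run against an exact separation oracle for $\mP$. Any guarantee that the algorithm has for all such convex sets applies to it, and each accepted point can be replaced by a feasible action that dominates it up to $\delta$. By Theorem \ref{thm:main}, a tractable set $\mP$ cannot in general be fixed in advance.

\begin{thebibliography}{99}
\bibitem{blackwell} D. Blackwell. An analog of the minimax theorem for vector payoffs. \textit{Pacific J. Math.}, 6, 1956.
\bibitem{bfps} G. Braun, S. Fiorini, S. Pokutta and D. Steurer. Approximation limits of linear programs (beyond hierarchies). \textit{FOCS}, 2012.
\bibitem{cdw} Y. Cai, C. Daskalakis and S. M. Weinberg. Reducing revenue to welfare maximization: approximation algorithms and other generalizations. \textit{SODA}, 2013.
\bibitem{cv} R. Carr and S. Vempala. Randomized metarounding. \textit{Random Structures \& Algorithms}, 20, 2002.
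\bibitem{dv} S. Dobzinski and J. Vondr\'ak. From query complexity to computational complexity. \textit{STOC}, 2012.
\bibitem{dv2} S. Dobzinski and J. Vondr\'ak. The computational complexity of truthfulness in combinatorial auctions. \textit{EC}, 2012.
\bibitem{dr} S. Dughmi and T. Roughgarden. Black-box randomized reductions in algorithmic mechanism design. \textit{SIAM J. Comput.}, 43, 2014.
\bibitem{fj} U. Feige and S. Jozeph. Separation between estimation and approximation. \textit{ITCS}, 2015.
\bibitem{fujita} T. Fujita, K. Hatano and E. Takimoto. Combinatorial online prediction via metarounding. \textit{ALT}, 2013.
\bibitem{garber} D. Garber. Efficient online linear optimization with approximation algorithms. \textit{NIPS}, 2017.
\bibitem{gm} D. Garber and M. Massalha. Blackwell's approachability with approximation algorithms. arXiv:2502.03919, 2025.
\bibitem{goldreich} O. Goldreich. \textit{Foundations of Cryptography, Volume 1}. Cambridge University Press, 2001.
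\bibitem{gos} J. Groth, R. Ostrovsky and A. Sahai. New techniques for noninteractive zero-knowledge. \textit{J. ACM}, 59, 2012.
\bibitem{gls} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \textit{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{gs} V. Guruswami and M. Sudan. Improved decoding of Reed--Solomon and algebraic-geometry codes. \textit{IEEE Trans. Inform. Theory}, 45, 1999.
\bibitem{hannan} J. Hannan. Approximation to Bayes risk in repeated play. \textit{Contributions to the Theory of Games}, 3, 1957.
\bibitem{hhll} E. Hazan, W. Hu, Y. Li and Z. Li. Online improper learning with an approximation oracle. \textit{NeurIPS}, 2018.
\bibitem{kkl} S. M. Kakade, A. T. Kalai and K. Ligett. Playing games with approximation algorithms. \textit{SIAM J. Comput.}, 39, 2009.
\bibitem{kv} A. Kalai and S. Vempala. Efficient algorithms for online decision problems. \textit{J. Comput. System Sci.}, 71, 2005.
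\bibitem{lrs} J. R. Lee, P. Raghavendra and D. Steurer. Lower bounds on the size of semidefinite programming relaxations. \textit{STOC}, 2015.
\bibitem{ly} R. J. Lipton and N. E. Young. Simple strategies for large zero-sum games with applications to complexity theory. \textit{STOC}, 1994.
\bibitem{rothvoss} T. Rothvoss. The matching polytope has exponential extension complexity. \textit{J. ACM}, 64, 2017.
\end{thebibliography}

\appendix
\section{Proof of Lemma \ref{lem:hard}}
\begin{proof}
Fix a large $k$ and write $S=S(k)$. Consider the zero-sum game in which the minimizer picks a satisfiable $k$-formula $\varphi$ and an unsatisfiable $k$-formula $\varphi'$, the maximizer picks a circuit $C$ of size at most $S$, and the payoff is $C(\varphi)-C(\varphi')$. If the value is at most $1/S$, the two marginals of an optimal strategy of the minimizer are the required $\Yes$ and $\No$.

Otherwise, by the minimax theorem, there is a distribution on circuits under which the acceptance probability of every satisfiable formula exceeds that of every unsatisfiable formula by more than $1/S$. By Hoeffding's inequality and a union bound over the at most $2^k$ formulas, some sample of $O(kS^2)$ circuits estimates all these probabilities to within $1/(3S)$. Comparing the sample average with a fixed threshold decides satisfiability of $k$-formulas with a circuit of size $O(kS^3)$. If this second case occurred for all large $k$, we would have $\NP\subseteq\Ppoly$.
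\end{proof}
\end{document}
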